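\documentclass[aps,pra,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ket}[1]{|#1\rangle}
\newcommand{\bra}[1]{\langle #1|}

\begin{document}

\title{Optimal isolation cost of classical domain and of branching of quantum histories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how much informational isolation is needed for a classical domain to emerge from an arbitrary interaction between a System and any number of ancillas. Tkachenko's Minimalistic Measurement Scheme (MMS) produces such a domain with a specially designed circuit. We show that every interaction admits a single generalized measurement whose classical records reproduce the joint state of the System and each ancilla, with trace-norm errors that add up to at most $200\,dd'$. Here $d$ and $d'$ are the dimensions of the System before and after the interaction. The number and sizes of the ancillas do not enter. It follows that isolating $200\,d^2d'/\epsilon$ ancillas makes each remaining one classical within $\epsilon$ in diamond norm. Explicit examples match the first bound, and for $d\ge2$ and small $\epsilon$ also the second, up to numerical factors. In the setting of quantum Darwinism, $d'=1$, this replaces the best previous cost, $O(d^4\ln d/\epsilon^2)$, by $\Theta(d^2/\epsilon)$. For a history of $N$ arbitrary interactions the cost is $\Theta(Nd^3/\epsilon)$.
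\end{abstract}
\maketitle

\section{Introduction}

Unitary evolution in Quantum Mechanics (QM) can entangle a System with an Apparatus, but it does not by itself turn this entanglement into a classical record. Von Neumann supplied the missing step as a postulate \cite{vN}. The decoherence program attributes it to an environment, and quantum Darwinism adds that observers learn about the System from separate fragments of that environment \cite{Zurek}. Tkachenko reduced the mechanism to two ancilla qubits \cite{MMS}. In his Minimalistic Measurement Scheme (MMS), one ancilla becomes classical on the condition that the other stays informationally isolated. Repeating the procedure makes the history of the System branch into classical alternatives.

MMS relies on gates designed to copy a chosen basis. It leaves open whether isolation produces a classical domain when the interaction is arbitrary, and at what price. Brand\~ao, Piani and Horodecki showed that most fragments of any large environment carry only classical information about one common measurement \cite{BPH}. Qi and Ranard proved that the number of exceptional fragments is bounded \cite{QR}, and Corr\^ea, Lami and Palazuelos improved the bound \cite{CLP}. In the last two works the error decreases as the inverse square root of the number of excluded fragments. The lower bound of Ref.~\cite{Col}, obtained for a pure loss channel, decreases as the inverse first power of the number of fragments.

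In this paper, we find the optimal cost as a function of both the accuracy and the dimension. As in MMS, the System may remain available after the interaction, so the result supplies Kraus operators and can be iterated in time. Section II reviews the earlier results. In Section III we derive the new bounds and construct interactions that saturate them. The central step is a proof that mean field theory for a central spin has an additive error independent of the size of the bath. Section IV applies the result to quantum histories.

\section{Minimalistic scheme and quantum Darwinism}

In MMS, a System qubit $S$ is coupled to a qubit $A$ by a controlled-NOT gate. Then $A$ is rotated and coupled in the same way to a qubit $X$. Tracing out $X$ gives \cite{MMS}
\begin{equation}
\label{mms}
\rho\rightarrow\sum_{\beta=0,1}\widehat M_\beta\,\rho\,\widehat M_\beta^\dagger\otimes\ket\beta\bra\beta_A ,
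\end{equation}
with Kraus operators $\widehat M_\beta$ set by the rotation. The same formula holds with $A$ and $X$ exchanged. Two observers who hold one ancilla each, and remain isolated from one another, thus have classical records of the same measurement.

We now let the premeasurement be any quantum channel $\Lambda$ from $S$ to $S'A_1\dots A_n$. Here $S'$ is the System after the interaction, and the ancillas $A_j$ have arbitrary finite dimensions. We write
\begin{equation}
d=\dim S,\qquad d'=\dim S',\qquad D=dd' .
\end{equation}
The setting of MMS is $d'=d$, that of Refs.~\cite{BPH,QR,CLP} is $d'=1$, and $d=1$ describes a fixed multipartite state.

An observer who has access to the System and to $A_j$, but to no other ancilla, sees the reduced channel $\Lambda_j$ from $S$ to $S'A_j$. By a {\it classical model} we mean the generalization of Eq.~(\ref{mms}),
\begin{equation}
\label{model}
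\mathcal E_j(\rho)=\sum_\beta\widehat M_\beta\,\rho\,\widehat M_\beta^\dagger\otimes\sigma_j^\beta ,\qquad \sum_\beta\widehat M_\beta^\dagger\widehat M_\beta=1 ,
\end{equation}
where $\sigma_j^\beta$ are states of $A_j$ and the Kraus operators are the same for all $j$. For an input $\rho$, possibly entangled with a reference system, the error of observer $j$ is
\begin{equation}
\epsilon_j(\rho)=\big\|[\mathrm{id}\otimes(\Lambda_j-\mathcal E_j)](\rho)\big\|_1 .
\end{equation}
Its maximum over inputs, $\epsilon_j$, is the diamond norm of $\Lambda_j-\mathcal E_j$.

Not every $\epsilon_j$ can be small, since the interaction may swap the System into an ancilla. Such ancillas must be made unavailable to all observers, like the $X$-qubit of MMS. We define the {\it isolation cost} $q(\epsilon)$ as the least number with the following property: every premeasurement with given $d,d'$ has a classical model and a set $X$ of at most $q(\epsilon)$ ancillas such that $\epsilon_j\le\epsilon$ for all $j\notin X$. In Ref.~\cite{QR}, $X$ is called a quantum Markov blanket.

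The best previous estimate known to us that is independent of the ancilla dimensions is Theorem 3.1 of Ref.~\cite{CLP}. For $d'=1$, it states that after excluding $q$ ancillas, every group of $m$ others obeys Eq.~(\ref{model}), with a common measurement, up to an error
\begin{equation}
\label{old}
4d^2\sqrt{m\ln d/q}\,.
\end{equation}
For single ancillas this gives $q(\epsilon)=O(d^4\ln d/\epsilon^2)$. For permutation-symmetric ancillas, de Finetti theorems give errors of order $1/n$, but their prefactors grow with the ancilla dimension \cite{CD,CKMR,NOP} (see Ref.~\cite{ZB} for a recent account). Jeronimo, Wu and Xu avoid that dependence at a slower rate \cite{JWX}. For $d=1$ their bound is $\sqrt{(D^2-1)/n}$, or $\sqrt{(D-1)/n}$ under Bose symmetry.

\section{Measurement scheme with arbitrary premeasurement}

\subsection{Isolation cost of classical domain}

Our main result is the following. {\it Every premeasurement has a classical model that reproduces the reduced evolution of the System exactly and satisfies, for all inputs $\rho$,}
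\begin{equation}
\label{main}
\sum_{j=1}^n\epsilon_j(\rho)\le200\,D .
\end{equation}
{\it If each observer is tested on a separate worst-case input, the same model satisfies}
\begin{equation}
\label{main2}
\sum_{j=1}^n\epsilon_j\le200\,dD .
\end{equation}
No symmetry among the ancillas is assumed. The observers share a fixed amount of nonclassicality, however numerous or large they are.

By Eq.~(\ref{main2}), at most $200\,dD/\epsilon$ ancillas have an error above $\epsilon$. Together with an example constructed in Section III D, this gives
\begin{equation}
\label{cost}
\frac{d^2d'}{32\,\epsilon}\le q(\epsilon)\le\frac{200\,d^2d'}{\epsilon}.
\end{equation}
The upper bound always holds. The lower bound holds for $d\ge2$ and $\epsilon\le1/(8D)$.

Suppose that all $\Lambda_j$ coincide. Replacing each $\sigma_j^\beta$ by its average over $j$, and using the triangle inequality in Eq.~(\ref{main}), we obtain
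\begin{equation}
\label{definetti}
\epsilon_j\le200\,D/n .
\end{equation}
For $d=1$ this is a de Finetti theorem: a bipartite state that extends to $n$ copies of its second party is within $200D/n$ of a separable state, where $D$ is the dimension of the {\it first} party. Section III D gives the matching lower bound $\min\{1,(D-1)/n\}$ for all $n$, $d$ and $d'$.

\subsection{Reduction to a central spin problem}

Let $K$ be a $D$-dimensional space. A {\it star operator} of strength $\xi$ is an operator on $KA_1\dots A_n$ of the form
\begin{equation}
\label{star}
H=Y+\sum_{j=1}^nW_j,\qquad\|W_j\|\le\xi ,
\end{equation}
where $W_j$ is Hermitian and acts on $KA_j$, and $Y$ is any Hermitian operator on $K$. We call $H$ {\it product-positive} if its expectation value is nonnegative in every product vector $b\otimes u_1\otimes\dots\otimes u_n$. In the next subsection we prove that {\it every product-positive star operator of strength $1$ obeys}
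\begin{equation}
\label{gap}
H\ge-200\,D .
\end{equation}
Thus the mean field ground state energy of a central spin is accurate to $O(D)$. Product-state approximations for other interaction graphs are studied in Ref.~\cite{BH}.

Here we deduce Eqs.~(\ref{main}) and (\ref{main2}) from Eq.~(\ref{gap}), using the standard duality between separable states and entanglement witnesses. Take $K$ to be the tensor product of a copy of $S$ with $S'$, and introduce the Choi operator $J=\sum_{xy}\ket x\bra y\otimes\Lambda(\ket x\bra y)$, of trace $d$. Let $\mathcal S$ be the compact convex set of operators of trace $d$ of the form
\begin{equation}
J'=\sum_\beta\ket{c_\beta}\bra{c_\beta}\otimes\sigma_1^\beta\otimes\dots\otimes\sigma_n^\beta .
\end{equation}
Write $\ket{c_\beta}=\sum_x\ket x\otimes\widehat M_\beta\ket x$. If $J'$ and $J$ have the same marginal on $K$, then $J'$ defines a classical model with the exact reduced evolution of the System. We denote the marginals on $KA_j$ by $J'_j$ and $J_j$.

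By convexity it suffices to consider pure inputs. Up to an isometry on the reference, these are $\sum_x\sqrt\tau\ket x\otimes\ket x$, where $\tau$ is a density matrix on the copy of $S$. Omitting identity factors, we have
\begin{equation}
\label{dual}
\epsilon_j(\rho)=\|\sqrt\tau(J'_j-J_j)\sqrt\tau\|_1=\max_{-\tau\le W_j\le\tau}\Tr\,W_j(J'_j-J_j).
\end{equation}
The smallest value of $\max_\rho\sum_j\epsilon_j(\rho)$ over such models is therefore
\begin{equation}
\label{minimax}
\min_{J'\in\mathcal S}\ \sup_H\ \Tr\,H(J'-J).
\end{equation}
Here $H=Y+\sum_jW_j$ runs over the convex set in which $-\tau\le W_j\le\tau$ for some common $\tau$. The unrestricted term $Y$ enforces equality of the marginals on $K$.

A bilinear function on a product of two convex sets, one of them compact, satisfies the minimax equality \cite{Sion}. We may thus fix $H$ first. Adding a constant to $H$ does not change $\Tr\,H(J'-J)$, so we set its minimum over unit product vectors to zero. Then $\min_{J'}\Tr\,HJ'=0$. For $\eta>0$, the operator $(\tau+\eta)^{-1/2}H(\tau+\eta)^{-1/2}$ is a product-positive star operator of strength $1$. Applying Eq.~(\ref{gap}) and letting $\eta\to0$ gives $H\ge-200D\tau$. Since $\Tr\,\tau J=1$, expression (\ref{minimax}) is at most $200D$, which proves Eq.~(\ref{main}).

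Finally, Eq.~(\ref{dual}) implies $\epsilon_j\le\|J'_j-J_j\|_1$. This norm is $d$ times the error at $\tau=1/d$, so Eq.~(\ref{main2}) follows.

\subsection{Accuracy of mean field approximation}

We now prove Eq.~(\ref{gap}). For $D=1$ a product vector is a ground state, so let $D\ge2$. Fix $D$, $n$ and the ancilla dimensions. Let $g\ge0$ be the least number such that $H\ge-g$ for all product-positive star operators of strength $1$. Product positivity implies $Y\ge-n$, so $g\le2n$ is finite. By scaling, a product-positive star operator of strength $\xi$ is bounded below by $-\xi g$. We will derive an inequality in which $g$ appears on both sides.

Take such an $H$ of strength $1$ and its ground state,
\begin{equation}
H\psi=-\gamma\psi,\qquad\gamma\le g .
\end{equation}
For $x,y\in K$, let $O_{xy}=\bra xO\ket y$ denote a partial matrix element, which is an operator on the ancillas. Indices $i,k$ refer to an orthonormal basis of $K$, and $\psi=\sum_k\ket k\otimes\psi_k$.

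{\it Weak filtering of the ground state.} For a vector $a\in K$, put
\begin{equation}
r=|a|^2,\qquad h=H_{aa}=Y_{aa}+\sum_jw_j,\qquad w_j=(W_j)_{aa}.
\end{equation}
Here $\|w_j\|\le r$. The $w_j$ act on different ancillas, so $h$ has a product ground state and $h\ge0$. We introduce the filter
\begin{equation}
T(a)=f(r)\,e^{-h},\qquad f(r)=(1-r/r_0)^{D+1},\qquad r_0=1/30 ,
\end{equation}
with $T=0$ for $r\ge r_0$. The filtered state is $\phi=T^{1/2}\psi$. Below, $0<r<r_0$ and $O^{(s)}=e^{sh}Oe^{-sh}$. Note that $W_j^{(s)}=e^{sw_j}W_je^{-sw_j}$ still acts only on $KA_j$.

Let $\partial_k$ and $\bar\partial_i$ be the derivatives with respect to $a_k$ and $\bar a_i$, and let $\Theta$ be the operator with entries $\Theta_{ik}=-\bar\partial_i(T^{-1}\partial_kT)$. Then
\[
T\Theta_{ik}=(\partial_iT)^\dagger T^{-1}\partial_kT-\bar\partial_i\partial_kT .
\]
The last term integrates to zero, because $T$ is twice continuously differentiable and has compact support. Hence
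\begin{equation}
\label{fisher}
\int d^{2D}a\,\bra\psi T\Theta\ket\psi=\int d^{2D}a\,\Big\|T^{-1/2}\sum_k(\partial_kT)\psi_k\Big\|^2\ge0 ,
\end{equation}
where both integrals are over $r<r_0$. This is an elementary case of the Bochner--Kodaira identity of complex analysis \cite{Demailly}, and an operator analog of the positivity of Fisher information.

We have $\partial_kh=H_{ak}$ and $\bar\partial_ih=H_{ia}$. Duhamel's formula gives
\begin{equation}
e^h\partial_ke^{-h}=-\int_0^1H_{ak}^{(s)}ds,\qquad
\bar\partial_iH_{ak}^{(s)}=H_{ik}^{(s)}+\int_0^s\big[H_{ia}^{(t)},H_{ak}^{(s)}\big]dt .
\end{equation}
The scalar factor $f$ contributes to $\Theta$ the operator
\begin{equation}
\frac{D+1}{r_0-r}+\frac{(D+1)\ket a\bra a}{(r_0-r)^2}\le\kappa(r)\equiv\frac{(D+1)r_0}{(r_0-r)^2}.
\end{equation}
Also, $\bra\psi T\Theta\ket\psi=\bra\phi\Theta^{(-1/2)}\ket\phi$, which shifts $s$ and $t$ to the interval $[-\frac12,\frac12]$. They stay in this interval from now on. The real part of Eq.~(\ref{fisher}) thus yields
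\begin{equation}
\label{basic}
0\le\int d^{2D}a\,\bra\phi\kappa+F\ket\phi,\qquad F=\int_{-1/2}^{1/2}G_s\,ds+\frac{B+B^\dagger}2 ,
\end{equation}
where
\begin{equation}
G_s=\frac{H^{(s)}+H^{(-s)}}2,\qquad B_{ik}=\iint_{t<s}\big[H_{ia}^{(t)},H_{ak}^{(s)}\big]\,dt\,ds .
\end{equation}
The eigenvalue equation reads $H^{(-1/2)}\phi=-\gamma\phi$. Since $G_{1/2}$ is the Hermitian part of $H^{(-1/2)}$,
\begin{equation}
\label{eigen}
\bra\phi G_{1/2}\ket\phi=-\gamma\|\phi\|^2 .
\end{equation}
It remains to compare $F$ with $G_{1/2}$.

{\it Size of individual terms.} Both $F$ and $G_s$ are star operators. The $j$th term of $G_s$ is $\cosh(s[w_j,\cdot\,])W_j$, which differs from $W_j$ in norm by at most $\cosh r-1\le r^2$.

Commutators between different ancillas vanish, so $B=\sum_jB_j$ with $B_j$ acting on $KA_j$. To bound $B_j$, put $O=W_j^{(t)}$ and $Q=W_j^{(s)}$, both of norm at most $e^r$. The operator with entries $O_{ia}Q_{ak}$ is $O\ket a\bra aQ$, of norm at most $re^{2r}$. The opposite ordering obeys the same bound, because for any unit vectors $\chi,\zeta$ on $KA_j$,
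\begin{equation}
\Big|\sum_{ik}\bra{\chi_i}Q_{ak}O_{ia}\ket{\zeta_k}\Big|^2
\le\sum_{ik}\|(Q^\dagger)_{ka}\chi_i\|^2\ \sum_{ik}\|O_{ia}\zeta_k\|^2\le r^2\|Q\|^2\|O\|^2 .
\end{equation}
The integration triangle has area $1/2$, so
\begin{equation}
\label{Bnorm}
\|B_j\|\le re^{2r}.
\end{equation}

{\it Comparison on product states.} Summing these norms would produce a factor $n$. Product positivity lets us avoid it. Fix a unit product vector $b\otimes u$, with $u=u_1\otimes\dots\otimes u_n$, and put
\begin{equation}
\hat a=a/|a|,\qquad E(x)=\bra uH_{xx}\ket u\ge0,\qquad\bar E=E(\hat a)+E(b).
\end{equation}
Let $P_j=\ket{u_j}\bra{u_j}$. For a family $O$ of operators $O_j$ on $A_j$, define
\begin{equation}
\Delta(O)=\Big(\sum_j\|[O_j,P_j]\|^2\Big)^{1/2}.
\end{equation}
The norm $\|[O_j,P_j]\|$ is the larger of $\|(1-P_j)O_ju_j\|$ and $\|(1-P_j)O_j^\dagger u_j\|$. Inserting $P_j+(1-P_j)$ between the factors of a commutator gives
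\begin{equation}
\label{comm}
\Big|\sum_j\bra{u_j}[O_j,Q_j]\ket{u_j}\Big|\le2\Delta(O)\Delta(Q).
\end{equation}

For $x\in K$, let $v_j$ be $(W_j)_{xx}$ minus its lowest eigenvalue. Then $0\le v_j\le2|x|^2$. Product positivity, applied to the lowest eigenvectors, gives $\sum_j\bra{u_j}v_j\ket{u_j}\le E(x)$. Therefore
\begin{equation}
\label{glaeser}
\Delta(W_{xx})^2\le\sum_j\bra{u_j}v_j^2\ket{u_j}\le2|x|^2E(x).
\end{equation}
This is a version of Glaeser's bound on the gradient of a nonnegative function \cite{Glaeser}. In particular, $\Delta(w)\le r\sqrt{2\bar E}$ and $\Delta(W_{bb})\le\sqrt{2\bar E}$.

Next take $x=\hat a+e^{i\theta}b$ in Eq.~(\ref{glaeser}) and average over $\theta$. We have $|x|^2\le4$, and $E(x)$ averages to $\bar E$. The vector $(1-P_j)(W_j)_{xx}u_j$ has Fourier components $(1-P_j)(W_j)_{\hat ab}u_j$ and $(1-P_j)(W_j)_{b\hat a}u_j$ at frequencies $\pm1$. Parseval's identity gives
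\[
\Delta(W_{\hat ab})=\Delta(W_{b\hat a})\le\sqrt{8\bar E}.
\]
We also have $\|[e^{sw_j},P_j]\|\le\frac12e^{r/2}\|[w_j,P_j]\|$. If $O$ is any of the families $W_{\hat ab}$, $W_{b\hat a}$, $W_{bb}$, the Leibniz rule for commutators now yields
\begin{align}
\Delta(O^{(s)})&\le e^r[\Delta(O)+\Delta(w)]\le e^r(1+r/2)\sqrt{8\bar E}\le3\sqrt{\bar E},\label{d1}\\
\Delta([w,O^{(s)}])&\le2r\Delta(O^{(s)})+2e^r\Delta(w)\le9r\sqrt{\bar E}.\label{d2}
\end{align}

Let $\langle\cdot\rangle$ denote the expectation value in $b\otimes u$. The operator $B_{bb}$ is $r$ times the integral of $\sum_j[(W_j)^{(t)}_{b\hat a},(W_j)^{(s)}_{\hat ab}]$ over the triangle. Equations (\ref{comm}) and (\ref{d1}) give
\begin{equation}
\label{Bprod}
|\langle B\rangle|\le9r\bar E .
\end{equation}
The second derivative of $H^{(s)}_{bb}$ with respect to $s$ is $\sum_j[w_j,[w_j,(W_j)^{(s)}_{bb}]]$. By Eqs.~(\ref{comm}) and (\ref{d2}), its expectation value is at most $26r^2\bar E$ in magnitude. The term linear in $s$ cancels in $G_s$, and $s^2/2\le1/8$, so
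\begin{equation}
\label{Gprod}
|\langle G_s\rangle-E(b)|\le4r^2\bar E .
\end{equation}

Now consider the star operator
\begin{equation}
H'=(1+10r)G_{1/2}+10h-F .
\end{equation}
Since $\langle h\rangle=rE(\hat a)$, Eqs.~(\ref{Bprod}) and (\ref{Gprod}) imply
\[
\langle H'\rangle\ge r\bar E\,[1-4r(2+10r)]\ge0 .
\]
The product vector was arbitrary, so $H'$ is product-positive. By the bounds on individual terms, its strength is at most
\[
2r^2+10r(1+r^2)+10r+re^{2r}\le22r .
\]
The definition of $g$ therefore gives $H'\ge-22rg$ on all states, including entangled ones. That is,
\begin{equation}
\label{self}
F\le(1+10r)G_{1/2}+10h+22rg .
\end{equation}

{\it Averaging over filters.} Expand $\psi$ in eigenspaces of $H_{\hat a\hat a}$, whose eigenvalues $\lambda$ are nonnegative. After normalization, the weight $\|\phi\|^2d^{2D}a$ becomes a mixture, over $\hat a$ and $\lambda$, of distributions of $r$ with densities proportional to $r^{D-1}f(r)e^{-\lambda r}$. In each of them $h$ takes the value $\lambda r$. We denote the average over this mixture by $\mathbb E$. Substituting Eqs.~(\ref{self}) and (\ref{eigen}) into Eq.~(\ref{basic}), we find
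\begin{equation}
\label{closed}
\gamma\le\mathbb E\,\kappa+10\,\mathbb E(\lambda r)+(22g-10\gamma)\,\mathbb E\,r .
\end{equation}

Because $f$ decreases, integration by parts gives $\int\lambda r^Dfe^{-\lambda r}dr\le D\int r^{D-1}fe^{-\lambda r}dr$. Hence $\mathbb E(\lambda r)\le D$. The functions $r$ and $\kappa(r)$ increase, so the decreasing factor $e^{-\lambda r}$ can only lower their averages. At $\lambda=0$, the variable $r/r_0$ has the beta distribution with parameters $D$ and $D+2$. Consequently,
\begin{equation}
\mathbb E\,r\le\frac{r_0D}{2D+2}\le\frac1{60},\qquad\mathbb E\,\kappa\le\frac{4D+2}{r_0}=120D+60 .
\end{equation}
Since $22g-10\gamma\ge0$, Eq.~(\ref{closed}) becomes
\[
\gamma\le130D+60+(22g-10\gamma)/60 .
\]
We can choose $H$ with $\gamma$ arbitrarily close to $g$. This gives $\frac45g\le130D+60\le160D$, or $g\le200D$, and completes the proof of Eq.~(\ref{gap}).

\subsection{Premeasurements that saturate the bounds}

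Our first example combines two known devices, the antisymmetric state \cite{CSW} and the random placement of a subsystem among flagged slots \cite{SO}. Each ancilla has the space $\mathbb C^D$ plus one orthogonal blank state. Choose $p=\min\{n,D-1\}$ ancillas uniformly at random. Put them, together with $K$, in the maximally mixed state on the totally antisymmetric subspace, and leave the others blank. The marginal on $K$ is maximally mixed, so this state equals $J/d$ for a channel.

Let $W_j$ swap $K$ with $A_j$, and vanish when $A_j$ is blank. It has norm $1$ and is nonnegative on separable states, while its expectation value in $J/d$ is $-p/n$. By Eq.~(\ref{dual}) with $\tau=1/d$, every classical model has, for every $j$,
\begin{equation}
\epsilon_j(\rho)\ge\min\{1,(D-1)/n\}.
\end{equation}
Thus Eqs.~(\ref{main}) and (\ref{definetti}) are optimal up to a numerical factor.

Our second example shows that the extra factor $d$ in Eq.~(\ref{main2}) is also necessary. Let $d\ge2$ and $L=(d-1)d'$, and choose an integer $k\ge L$. Label the ancillas by $j=(x,y,s,i)$, where $x\ne y$ are basis labels of $S$, $s=1,\dots,d'$, and $i=1,\dots,k$. There are $n=dLk$ of them. Each has three states: blank, $\ket0$ and $\ket1$.

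In the configuration $\ket{\chi_x}$, all ancillas with first label $x$ are in $\ket0$ and the others are blank. The configuration $\ket{\chi_{xysi}}$ differs from $\ket{\chi_x}$ only in that ancilla $(x,y,s,i)$ is in $\ket1$. All these configurations are orthonormal, so the map
\begin{equation}
\label{hub}
\ket y\rightarrow\frac1{\sqrt2}\ket1_{S'}\ket{\chi_y}-\frac1{\sqrt{2Lk}}\sum_{x\ne y}\sum_{s,i}\ket s_{S'}\ket{\chi_{xysi}}
\end{equation}
is an isometry. Fix $j=(x,y,s,i)$ and consider the vectors $\ket\mu=\ket{x,1}$ and $\ket\nu=\ket{y,s}$ of $K$. From Eq.~(\ref{hub}),
\begin{equation}
\bra{\mu,1}J_j\ket{\mu,1}=0,\qquad
\bra{\nu,0}J_j\ket{\nu,0}=\frac{k-1}{2Lk},\qquad
\bra{\mu,0}J_j\ket{\nu,1}=-\frac1{2\sqrt{Lk}} .
\end{equation}
With $t=\sqrt{L/k}\le1$, define
\begin{equation}
W=\ket{\mu,1}\bra{\mu,1}+t^2\ket{\nu,0}\bra{\nu,0}+t\big(\ket{\mu,0}\bra{\nu,1}+\ket{\nu,1}\bra{\mu,0}\big).
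\end{equation}
This is the partial transpose of the positive rank-one operator built from $\ket{\mu,1}+t\ket{\nu,0}$. Hence $\Tr\,WJ'_j\ge0$ in every classical model. For the actual channel,
\[
\Tr\,WJ_j\le\frac{t^2}{2L}-\frac t{\sqrt{Lk}}=-\frac1{2k}.
\]
The operator $W$ has norm $1$ and involves only the input labels $x$ and $y$. Thus $W/2$ is allowed in Eq.~(\ref{dual}) for $\tau=(\ket x\bra x+\ket y\bra y)/2$, and
\begin{equation}
\label{hubbound}
\epsilon_j\ge\frac1{4k}=\frac{d(d-1)d'}{4n}\qquad\text{for every }j .
\end{equation}
The gain over the first example arises because each observer concentrates the input on a different pair of levels.

For $\epsilon\le1/(8D)$, take $k=\lfloor1/(8\epsilon)\rfloor\ge D$. Every ancilla then has an error of at least $2\epsilon$, so all of them must be isolated. Their number is at least $d^2d'/(32\epsilon)$, which proves the lower bound in Eq.~(\ref{cost}).

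\subsection{Observers with a choice of ancillas}

Since the ancillas have arbitrary size, the above results cover any fixed partition into groups. Equation (\ref{old}) also allows the groups to overlap. For this case we prove the following. {\it For any integers $m\ge1$ and $k\ge2$, there are a set $X$ of at most $(k-1)m$ ancillas and a single set of Kraus operators such that every group $R$ of at most $m$ ancillas outside $X$ obeys Eq.~(\ref{model}), for suitable states $\sigma_R^\beta$, with diamond-norm error}
\begin{equation}
\label{groups}
\epsilon_R\le\frac dk\left[2+8D^2(D+1)\ln k\right].
\end{equation}
For $d'=1$ this is of the order of the square of Eq.~(\ref{old}), with $\ln k$ in place of $\ln d$. We use the greedy conditioning of Refs.~\cite{BPH,QR}, but with a different potential and a different final approximation.

Let $\omega$ be the state obtained from $J/d$ by replacing $K$ with the maximally mixed state with probability $1/k$. Then $\|\omega-J/d\|_1\le2/k$. Suppose some ancillas are measured, giving a record $x$ with probability $p_x$. The conditional state of $K$ obeys $\rho_x\ge1/(kD)$. The potential $\sum_xp_x\ln\det(D\rho_x)$ therefore lies between $-D\ln k$ and $0$.

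For an unmeasured group $R$, let $I_x(R)\ge0$ be the largest average decrease of $\ln\det\rho_x$ under a two-outcome measurement on $R$. In each round, choose the group of at most $m$ ancillas, possibly empty, that maximizes $\sum_xp_xI_x(R)$, and perform the optimal measurements. In one of the first $k$ rounds the potential drops by at most $(D\ln k)/k$. Let $X$ be the set measured before that round, and $x$ its record. Then every allowed $R$ satisfies
\begin{equation}
\label{greedy}
\sum_xp_xI_x(R)\le(D\ln k)/k .
\end{equation}

Fix $x$ and $R$, let $\omega^x$ be the conditional state of $KR$, and put $\Omega=\rho_x^{-1/2}\omega^x\rho_x^{-1/2}$. For each unit $b\in K$, $\Omega_{bb}$ is a state of $R$. Consider a measurement $\{\Pi_y\}$ on $R$ with two outcomes of probabilities $\pi_y$, and put $F_y=\Tr_R(\Pi_y\Omega)$. The updated state of $K$ is $\rho_x^{1/2}F_y\rho_x^{1/2}/\pi_y$. Hadamard's determinant inequality, in any orthonormal basis $\{b\}$, gives
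\begin{equation}
I_x(R)\ge-\sum_y\pi_y\ln\det\frac{F_y}{\pi_y}\ge\sum_{b,y}\pi_y\ln\frac{\pi_y}{(F_y)_{bb}}\ge\sum_{b,y}\Big(\sqrt{\pi_y}-\sqrt{(F_y)_{bb}}\Big)^2 .
\end{equation}
The last step bounds each relative entropy from below by the squared Hellinger distance. So for any projector $\Pi$, the quantity $\sqrt{\Tr\,\Pi\Omega_{bb}}$ varies by at most $2\sqrt{I_x(R)}$ as $b$ ranges over unit vectors.

Choose finitely many unit vectors $b$, with probabilities $\mu_b$, that reproduce the uniform average of $(\ket b\bra b)^{\otimes2}$. That average is $(1+\mathrm{swap})/[D(D+1)]$, which gives the usual inversion formula \cite{Scott},
\begin{equation}
\Omega=D\sum_b\mu_b\ket b\bra b\otimes\tilde\sigma_b,\qquad\tilde\sigma_b=(D+1)\Omega_{bb}-\Tr_K\Omega .
\end{equation}
Each $\tilde\sigma_b$ has unit trace. Let $\Pi$ project on its negative part, and put $z=\sqrt{\Tr\,\Pi\Omega_{bb}}$ and $\bar z=\sqrt{\Tr(\Pi\Omega)/D}$. Since $\bar z^2$ is an average of $\Tr\,\Pi\Omega_{b'b'}$ over a basis, $|z-\bar z|\le2\sqrt{I_x(R)}$. The negative part has trace
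\begin{equation}
D\bar z^2-(D+1)z^2=D(D+1)(\bar z-z)^2-[D\bar z-(D+1)z]^2\le4D(D+1)I_x(R).
\end{equation}

For $\beta=(x,b)$, let $\sigma_R^\beta$ be the normalized positive part of $\tilde\sigma_b$. It differs from $\tilde\sigma_b$ by at most $8D(D+1)I_x(R)$ in trace norm. The vectors $\ket{c_\beta}=(dDp_x\mu_b\rho_x)^{1/2}\ket b$ do not depend on $R$. They satisfy $\sum_\beta\ket{c_\beta}\bra{c_\beta}=d\,\omega_K$, which is the Choi operator of a channel, so they define valid Kraus operators. By Eq.~(\ref{greedy}), the resulting Choi operator on $KR$ differs from that of $\Lambda$ in trace norm by at most the right side of Eq.~(\ref{groups}). This norm bounds $\epsilon_R$, and the claim follows.

For $D\ge2$, the dependence on $k$ is optimal up to the logarithm. Take the first example of Section III D with $p=1$ and $n=km$. Some $m$ ancillas remain outside $X$, and they contain the occupied slot with probability $1/k$. Swapping $K$ with that slot, when it is present, is a witness that gives $\epsilon_R\ge1/k$.

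\section{Branching of histories under arbitrary interactions}

Now let the System, with $d'=d$, undergo $N$ successive premeasurements $\Lambda^{(1)},\dots,\Lambda^{(N)}$. Each involves fresh ancillas and may include any free evolution of the System. Observer $j$ collects the ancillas $A_j^{(1)},\dots,A_j^{(N)}$. Between steps, this observer may perform any operation on the System, the ancillas collected so far and a private memory.

We replace each step by its classical model from Section III A. Let $\epsilon_j^{\rm hist}$ be the largest trace-norm change of the final state in any such experiment. The steps can be replaced one at a time. Each replacement costs at most the diamond-norm error $\epsilon_j^{(l)}$ of that step, and later operations cannot increase the trace norm. Equation (\ref{main2}) then gives
\begin{equation}
\label{hist}
\sum_j\epsilon_j^{\rm hist}\le\sum_{l=1}^N\sum_j\epsilon_j^{(l)}\le200\,Nd^3 .
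\end{equation}
Thus, after isolating at most $200Nd^3/\epsilon$ observers, each of the others sees classical branching with accuracy $\epsilon$. Without interventions, the state available to such an observer is within $\epsilon$ of
\begin{equation}
\sum_{\beta_1,\dots,\beta_N}\widehat C_\beta\,\rho\,\widehat C_\beta^\dagger\otimes\bigotimes_{l=1}^N\sigma_j^{(l),\beta_l},\qquad
\widehat C_\beta=\widehat M^{(N)}_{\beta_N}\cdots\widehat M^{(1)}_{\beta_1}.
\end{equation}

The operators $\widehat C_\beta$ have the form of the generalized history operators of Ref.~\cite{MMS}. They are common to all observers and independent of the initial state. The probabilities $\Tr\,\widehat C_\beta\rho\widehat C_\beta^\dagger$ are additive, as required of consistent histories \cite{Griffiths}: summing over any $\beta_l$ restores the exact reduced evolution at step $l$. Connections between histories and redundant records have been developed in Refs.~\cite{RZZ,Strasberg}. Equation (\ref{hist}) needs no assumption that such records are present.

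For $d\ge2$ and $\epsilon\le1/(8d^2)$, this cost is optimal, up to a numerical factor, among descriptions that assign a classical model to each step. To see this, use Eq.~(\ref{hub}) at every step and give its ancillas to a new set of observers each time. An observer can test the relevant step by supplying a fresh input and retaining the output. By Eq.~(\ref{hubbound}), at least $Nd^3/(32\epsilon)$ observers must then be isolated.

\section{Summary}

In this work, we extended the conditional emergence of a classical domain from the MMS circuit to all interactions between a System and its ancillas. A single generalized measurement describes the mutually isolated observers with a total error that depends only on the dimension of the System. The isolation cost at small $\epsilon$ is $\Theta(d^2d'/\epsilon)$ for one interaction and $\Theta(Nd^3/\epsilon)$ for a history of $N$ steps. The same argument gives a de Finetti theorem with the optimal error $\Theta(\min\{1,D/n\})$, independent of the dimension of the extended party.

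The result limits what kind of information the ancillas carry. It does not guarantee that the records $\sigma_j^\beta$ are distinguishable, which cannot hold for all interactions, and the minimax argument does not give the Kraus operators in closed form. We have not optimized the constant $200$. We also leave open the cost for $\epsilon>1/(8D)$, where only the upper bound in Eq.~(\ref{cost}) is proved, and the logarithm and powers of $D$ in Eq.~(\ref{groups}) for overlapping groups.

\end{document}
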